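\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eW}{\widetilde W}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\bh}{\mathbf{h}}

\begin{document}

\title[ADLVs depend on the residue field]{Connected components and closure relations of affine Deligne--Lusztig varieties depend on the residue field}
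\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nonemptiness and dimension of an affine Deligne--Lusztig variety $X_x(b)$ in the affine flag variety are determined by Weyl group combinatorics. We prove that connected components and closure relations are not: for $\GL_n$, they depend on the cardinality $q$ of the residue field. The number of $J_b(F)$-orbits of connected components can be any eventually constant function of $q$. A closure relation, between affine Deligne--Lusztig varieties or between Newton strata, can hold for any prescribed finite or cofinite set of $q$. Both results come from a universality theorem, which realizes binomial equations with exponents polynomial in $q$ by Newton strata. All of our examples are minuscule, and so occur in moduli of $p$-divisible groups with Iwahori level structure.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

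Affine Deligne--Lusztig varieties serve as group-theoretic models for isogeny classes in the reduction of Shimura varieties; see \cite{Rap}. Mili\'cevi\'c, Schwer, and Thomas \cite{MST} name four foundational problems about them: nonemptiness, dimension, connected components, and closure relations. They reformulate the first two in terms of positively folded galleries in an apartment. Such galleries carry no information about the local field, and it is natural to ask whether the other two problems have answers of the same kind.

This paper shows that they do not. We fix the combinatorial data and let the local field vary. Nonemptiness and dimension then stay the same, while connected components and closure relations change with the residue field, in a way which can be prescribed in advance.

\subsection{History of the problem}

We recall here the results which make a combinatorial answer plausible. G\"ortz, Haines, Kottwitz, and Reuman \cite{GHKR} reduce nonemptiness and dimension of $X_x(b)$ to intersections of orbits, and these intersections are described by galleries in \cite{MST}. He expresses the same invariants through class polynomials of affine Hecke algebras, in both equal and mixed characteristic \cite{HeAnnals,HeCDM}. Orbits of top-dimensional irreducible components are also counted combinatorially; see Schremmer \cite{Sch} and Sadhukhan \cite{Sad}.

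The known general answers to the other two problems are uniform in the field as well. Connected components of closed affine Deligne--Lusztig varieties were determined at hyperspecial level by Viehmann, Chen--Kisin--Viehmann, and Nie \cite{VieConn,CKV,Nie}. The unions over the admissible set at parahoric level were treated by He--Zhou and Gleason--Lim--Xu \cite{HZ,GLX}. Closures of Newton strata are governed by the dominance order in hyperspecial double cosets, by Viehmann \cite{VieNewton}, and in the Iwahori double cosets of cordial elements, by Mili\'cevi\'c and Viehmann \cite{MV}. Schremmer and Viehmann \cite{SV} give uniform descriptions in further cases of small depth.

The work closest to ours is that of Trentin and Viehmann \cite{TV}. They show that the closure of a Newton stratum in an Iwahori double coset need not be a union of strata, as a consequence of the failure of equidimensionality. This rules out the simplest closure rule, but leaves room for a more elaborate combinatorial one. We know of no earlier example in which the closure relations, or the number of orbits of connected components, vary with the field.

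\subsection{Main results and key ideas}

We now state the three main theorems and indicate how they are proved.

Let $F$ be a nonarchimedean local field with residue field $\F_q$, and let $\eW=\Z^n\rtimes S_n$ be the extended affine Weyl group of $\GL_n$. For every $F$, a Newton polygon $\nu$ determines a $\sigma$-conjugacy class $[b_\nu]$. A pair $(x,\nu)$ with $x\in\eW$ thus defines, for all $F$ at once, a variety $X_x(b_\nu)$ and a Newton stratum $\cN_x(b_\nu)=[b_\nu]\cap IxI$. We call $x$ \emph{minuscule} if it is $\mu$-admissible for some $\mu=(1,\dots,1,0,\dots,0)$. The remaining notation is reviewed in Section~\ref{sec:prelim}.

\begin{thm}\label{thm:components}
Let $f$ be an eventually constant function from the prime powers to the positive integers. There exist $n$, a minuscule $x\in\eW$, and $\nu$ such that for every $F$,
\[
\#\bigl(J_{b_\nu}(F)\backslash\pi_0(X_x(b_\nu))\bigr)=f(q).
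\]
\end{thm}

\begin{thm}\label{thm:closure}
Let $\cS$ be a finite or cofinite set of prime powers.
\begin{enumerate}
\item There exist $n$, a minuscule $x\in\eW$, and $\nu,\nu'$ such that for every $F$, the strata $\cN_x(b_\nu)$ and $\cN_x(b_{\nu'})$ are nonempty, and
\[
\cN_x(b_{\nu'})\subset\overline{\cN_x(b_\nu)}\ \text{ if }q\in\cS,\qquad
\cN_x(b_{\nu'})\cap\overline{\cN_x(b_\nu)}=\emptyset\ \text{ if }q\notin\cS.
\]
\item There exist $n$, minuscule $x,x'\in\eW$, and $\nu$ such that for every $F$, the varieties $X_x(b_\nu)$ and $X_{x'}(b_\nu)$ are nonempty, and
\[
X_{x}(b_{\nu})\subset\overline{X_{x'}(b_\nu)}\ \text{ if }q\in\cS,\qquad
X_{x}(b_{\nu})\cap\overline{X_{x'}(b_\nu)}=\emptyset\ \text{ if }q\notin\cS.
\]
\end{enumerate}
\end{thm}

For $F=\Q_p$ and minuscule $x$, Dieudonn\'e theory identifies the points of $X_x(b)$ with those of a Kottwitz--Rapoport stratum in a Rapoport--Zink space of chains of $p$-divisible groups. For instance, there are two such strata for which the first lies in the closure of the second when $p=101$, and does not meet this closure for any other prime.

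Both theorems rest on a universality statement, in the spirit of Mn\"ev \cite{Mnev} and Vakil \cite{Vakil}. A \emph{binomial system} $\Sigma$ is a list of equations
\begin{equation}\label{eq:system}
\prod_{i=1}^N\xi_i^{A_{li}(q)}=\lambda_l\prod_{i=1}^N\xi_i^{B_{li}(q)}\qquad(1\le l\le N'),
\end{equation}
where the $A_{li}$ and $B_{li}$ are polynomials with nonnegative integer coefficients, and each side of each equation has at least one nonzero exponent. These equations cut out a reduced closed subscheme $Z_\Sigma(q)$ of $\A^N\times\Gm^{N'}$, with coordinates $\xi_i$ and $\lambda_l$. Here and below, all schemes are replaced by their perfections.

\begin{thm}\label{thm:universality}
For every binomial system $\Sigma$, there exist $n$, a minuscule $x\in\eW$, and $\nu$ with the following property. For every $F$, the Newton stratum $\cN_x(b_\nu)$ is isomorphic to an open subscheme of $Z_\Sigma(q)\times\A^\infty$ which surjects onto $Z_\Sigma(q)$.
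\end{thm}

It follows that all toric singularities occur, and that the topology of a fixed Newton stratum need not stabilize for large $q$.

\begin{corollary}\label{cor:more}
\leavevmode
\begin{enumerate}
\item For every affine toric variety $Z$, some Newton stratum $\cN_x(b_\nu)$ has an irreducible component which is open in $Z\times\A^\infty$ and surjects onto $Z$.
\item For every $m\ge1$, there exist $n,x,\nu$ such that for every $F$, the stratum $\cN_x(b_\nu)$ has five irreducible components. The intersection of one pair of them has $\gcd(q+1,m)$ connected components, and every other pair has connected intersection.
\end{enumerate}
\end{corollary}

The source of the dependence on $q$ is the single equation $\xi^q=\lambda\xi^m\zeta$. Its solution set is the union of $\{\xi=0\}$ and the closure of $\{\xi\ne0,\ \lambda\zeta=\xi^{q-m}\}$. These two pieces meet if $q>m$ and are disjoint if $q<m$, although their dimensions do not change. The task is to find such equations inside Newton strata, with no unwanted solutions, and we do so in two steps.

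First, we construct minuscule elements $x$ for which the Newton polygon on $IxI$ is read off from Gaussian elimination on a triangular matrix whose rows and columns have been shuffled. Fixing the polygon forces some pivots to be invertible, and forces a corner of certain other pivots to be nilpotent as a Frobenius-linear map. This step uses classical ideas: structure equations from Cartier theory \cite{Zink}, the Hodge--Newton decomposition of Katz \cite{Katz}, and the constancy of isoclinic slope divisible groups \cite{OZ}. We prove the versions that we need.

Second, we program this elimination. A monomial is stored as the product of the subdiagonal entries of a Hessenberg block. Bordering the block copies the monomial into a Schur complement and yields a larger Hessenberg block storing the same monomial, so the monomial can be read any number of times. A nilpotency condition then compares one stored monomial with a Frobenius power of another.

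\subsection{Discussion of the general case}

We point out some questions which our theorems leave open. The construction uses separate slopes for the separate steps of the elimination, so our classes $[b]$ are not basic. We do not know whether Theorem~\ref{thm:components} or Theorem~\ref{thm:closure}(2) holds for basic $b$, nor whether $x$ can be chosen to index an Ekedahl--Oort stratum at hyperspecial level. The rank $n$ grows with the prescribed data, and we have not tried to minimize it.

We also do not prove a converse to Theorem~\ref{thm:components}. In view of Corollary~\ref{cor:more}(2), the number of orbits of connected components might depend on congruences for $q$. Finally, the invariants in our examples depend on $F$ only through $q$. It would be interesting to know whether they can ever distinguish $\Q_p$ from $\F_p((t))$.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation and introduces boards and schedules, which encode a shuffled triangular matrix and its elimination. Section~\ref{sec:newton} relates elimination to Newton polygons, and Section~\ref{sec:adlv} transfers this relation to affine Deligne--Lusztig varieties. We construct the board for a binomial system in Section~\ref{sec:boards}, and prove the results above in Section~\ref{sec:proofs}.

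\section{Preliminaries}\label{sec:prelim}

Sections~\ref{sec:notation} and~\ref{sec:defs} collect standard material. Section~\ref{sec:inflations} introduces a class of morphisms which preserve the topological properties we study, and Section~\ref{sec:schedules} defines our combinatorial input.

\subsection{Notation}\label{sec:notation}

Let $t$ be a uniformizer of $F$, and let $k=\overline{\F}_q$. All $k$-algebras and $k$-schemes are perfect, and hence reduced. In particular $\A^r$ and $\Gm$ denote perfections, and $\A^\infty$ has countably many coordinates. For a $k$-algebra $R$, put $\cO_R=R[[t]]$ in equal characteristic and $\cO_R=W(R)\otimes_{W(\F_q)}\cO_F$ in mixed characteristic. This ring is $t$-adically complete and $t$-torsion free, with $\cO_R/t=R$. We write $[a]$ for the Teichm\"uller lift of $a\in R$, and $\sigma$ for the $q$-Frobenius of $R$ and of $\cO_R$. Let $L=\cO_k[1/t]$.

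The Iwahori subgroup $I$ is the group scheme whose $R$-points are the elements of $\GL_n(\cO_R)$ which are upper triangular modulo $t$. We identify $\eW$ with the group of monomial matrices whose nonzero entries are powers of $t$. By \cite{KR}, an element $x\in\eW$ is minuscule if and only if both $x$ and $tx^{-1}$ map every lattice of the standard chain into itself. Equivalently, both matrices are integral and upper triangular modulo $t$.

\subsection{Affine Deligne--Lusztig varieties and Newton strata}\label{sec:defs}

By the Dieudonn\'e--Manin classification, the $\sigma$-conjugacy class $[b]$ of $b\in\GL_n(L)$ is determined by the Newton polygon of $b\sigma$. Moreover, the $\sigma$-centralizer $J_b(F)$ of $b$ does not grow when $k$ is replaced by a larger algebraically closed field. The \emph{affine Deligne--Lusztig variety}
\[
X_x(b)=\{gI\mid g^{-1}b\sigma(g)\in IxI\}
\]
is locally closed in the affine flag variety and locally perfectly of finite type \cite{Zhu,BS,HV}. The group $J_b(F)$ acts on it by left multiplication. The \emph{Newton stratum} $\cN_x(b)$ is the locally closed subscheme of $IxI$ whose geometric points have the Newton polygon of $b$.

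We use two standard consequences of the Bruhat decomposition. First, there is a subscheme $\A^{\ell(x)}\subset I$ such that $(i,u)\mapsto ixu$ is an isomorphism $I\times\A^{\ell(x)}\to IxI$. Putting $Y=\sigma^{-1}(u)i$, we obtain an isomorphism
\begin{equation}\label{eq:coset}
IxI\cong I\times\A^{\ell(x)}
\end{equation}
under which the element with coordinates $(Y,u)$ is $\sigma$-conjugate to $Yx$.

Second, let $P\supset I$ be a parahoric subgroup. \'Etale locally on the scheme $\{gI\mid g^{-1}b\sigma(g)\in PxI\}$, we can choose $g$ and write $g^{-1}b\sigma(g)=Yxi$ with $Y\in P$ and $i\in I$. After replacing $g$ by $g\sigma^{-1}(i)^{-1}$ and changing $Y$ accordingly, we have
\begin{equation}\label{eq:rep}
g^{-1}b\sigma(g)=Yx,\qquad Y\in P.
\end{equation}

\subsection{Inflations}\label{sec:inflations}

\begin{definition}
A morphism $V\to Z$ is an \emph{inflation} if it is surjective and $V$ is isomorphic over $Z$ to an open subscheme of $Z\times\A^r$, for some $0\le r\le\infty$.
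\end{definition}

Inflations are stable under composition and base change.

\begin{lemma}\label{lem:inflation}
Under an inflation, taking preimages commutes with taking closures. It also induces bijections on the connected components and on the irreducible components of any locally closed subset.
\end{lemma}

\begin{proof}
An inflation is open and surjective. Its fibers are nonempty open subsets of affine spaces, so they are irreducible. These properties imply the assertions.
\end{proof}

\subsection{Boards and schedules}\label{sec:schedules}

A board specifies a shape of matrix, and a schedule specifies conditions on its Gaussian elimination.

\begin{definition}
A \emph{board} of size $d$ is a total order $\prec$ on a set of \emph{rows} $r_1,\dots,r_d$ and \emph{columns} $c_1,\dots,c_d$, together with a set of \emph{marked pairs} $(r_i,c_j)$, in each of which $c_j$ is the immediate successor of $r_i$. The board is \emph{complete} if every row and column is in a marked pair. A \emph{filling} over $R$ is a $d\times d$ matrix $M$ over $R$ such that $M_{ij}=0$ if $c_j\prec r_i$, and $M_{ij}\in R^\times$ if $(r_i,c_j)$ is marked.
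\end{definition}

\begin{definition}\label{def:schedule}
A \emph{schedule} of size $d$ consists of integer \emph{weights} $h_1\ge\dots\ge h_d\ge2$ and a partition of $\{1,\dots,d\}$ into intervals, called \emph{blocks}. The weights must drop strictly from each block to the next. The weights within a block must be either $(h,\dots,h)$, in which case the block is \emph{plain}, or $(h,\dots,h,h-1)$ with at least two terms, in which case it is \emph{nilpotent of weight $h$}.

The \emph{polygon} $\nu$ of the schedule has slope $m/H$ with multiplicity $H$ for each block, where $m$ is the size of the block and $H$ is the sum of its weights.
\end{definition}

Suppose that the leading principal minors of $M$ which end at the end of a block are all units. The \emph{pivot} of a block is then the Schur complement
\[
S=M_{\beta\beta}-M_{\beta\alpha}M_{\alpha\alpha}^{-1}M_{\alpha\beta},
\]
where $\beta$ is the block and $\alpha$ is the union of the earlier blocks. Write $S^\circ$ for $S$ with its last row and column deleted.

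\begin{definition}
The matrix $M$ \emph{passes} the schedule if these minors are units and, for each nilpotent block of size $m$ and weight $h$, the pivot satisfies
\[
S^\circ\,\sigma^h(S^\circ)\cdots\sigma^{(m-2)h}(S^\circ)=0.
\]
\end{definition}

This is a locally closed condition, and it can be checked at geometric points. Over a field, the displayed equation says that $S^\circ\sigma^h$ is nilpotent. Note that the condition does not involve the weights of the plain blocks.

\section{Newton polygons and Gaussian elimination}\label{sec:newton}

In this section we fix a schedule, and show that passing it is a condition on a Newton polygon. Section~\ref{sec:modules} defines the relevant modules and states the result as Proposition~\ref{prop:newton}. Section~\ref{sec:splitting} reduces it to the case of one block, which is treated in Section~\ref{sec:oneblock}.

\subsection{Modules given by structure equations}\label{sec:modules}

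Let $\E=\cO_R[[\Phi]]$ be the twisted power series ring with $\Phi a=\sigma(a)\Phi$. It is complete with respect to $(t,\Phi)$, so a square matrix over $\E$ is invertible if and only if its reduction to $R$ is. For $U\in\GL_d(\E)$, let $D(U)$ be the left $\E$-module with generators $f_1,\dots,f_d$ and relations
\begin{equation}\label{eq:structure}
\Phi^{h_i}f_i=tu_i,\qquad\text{where } u_i=\sum_jU_{ij}f_j.
\end{equation}
Thus $D(U)=\E^d/\E^d(\Phi^\bh-tU)$, where $\Phi^\bh$ is the diagonal matrix with entries $\Phi^{h_i}$. We write $M\in\GL_d(R)$ for the \emph{transpose} of the reduction of $U$.

The module $D=D(U)$ is free over $\cO_R$ of rank $n=\sum h_i$, with basis $\Phi^lf_i$ for $0\le l<h_i$. To see this, identify $\cO_R^n$ with the span of the corresponding monomials in $\E^d$. The map $\E^d\oplus\cO_R^n\to\E^d$ given by $(a,v)\mapsto a(\Phi^\bh-tU)+v$ is bijective modulo $t$. It is therefore bijective, since both sides are $t$-adically complete and $t$-torsion free.

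Both the $f_i$ and the $u_i$ generate $D$ over $\E$, so
\begin{equation}\label{eq:bounds}
\Phi^{h_1}D\subset tD\subset\Phi^{h_d}D.
\end{equation}
Hence $\Phi$ is bijective on $D[1/t]$, the operator $t\Phi^{-1}$ preserves $D$, and at each geometric point the slopes lie in $[1/h_1,1/h_d]$. The quotient $D/\Phi D$ is free over $R$ with basis $f_1,\dots,f_d$, and the image of $u_i$ in it is the $i$th column of $M$.

\begin{prop}\label{prop:newton}
Let $U\in\GL_d(\E)$.
\begin{enumerate}
\item If $R$ is an algebraically closed field, then $D(U)$ has Newton polygon $\nu$ if and only if $M$ passes the schedule.
\item If $R$ is a strictly henselian local ring and $M$ passes the schedule, then $(D(U),\Phi)$ is obtained by base change from $k$.
\end{enumerate}
\end{prop}

\subsection{Separating the blocks}\label{sec:splitting}

We first show that the polygon forces the required minors to be nonzero.

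\begin{lemma}\label{lem:minors}
Suppose that $R$ is an algebraically closed field and that $D=D(U)$ has Newton polygon $\nu$. If a block ends at $e<d$, then the leading $e\times e$ minor of $M$ is nonzero.
\end{lemma}

\begin{proof}
Put $a=h_{e+1}<h_e$. The slopes of $\nu$ which are at least $1/a$ are exactly those of the blocks after $e$. Let $D'$ be the intersection of $D$ with the corresponding summand of $D[1/t]$. Then $D'$ is saturated and stable under $\Phi$ and $t\Phi^{-1}$, and $D'\cap\Phi D=\Phi D'$. Its rank is $\sum_{i>e}h_i$. Its slopes sum to $d-e$, so its image $K$ in $D/\Phi D$ has dimension $d-e$.

Write $\bar D'\subset\bar D$ for the reductions modulo $t$. The kernel of
\[
\Phi^l\colon\bar D/\Phi\bar D\longrightarrow\Phi^l\bar D/\Phi^{l+1}\bar D
\]
is spanned by the $f_i$ with $h_i\le l$. For $0\le l<a$, the image of $K$ under this map therefore has dimension at least $\#\{i>e\mid h_i>l\}$. These lower bounds add up to $\dim\bar D'$, and so
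\begin{equation}\label{eq:zero}
\bar D'\cap\Phi^a\bar D=0.
\end{equation}
In particular $\Phi^a\bar D'=0$. Hence $K$ is contained in the span of $f_{e+1},\dots,f_d$, and it equals this span by dimension.

If the minor vanishes, then $D'$ contains an element $v\in\sum_{i\le e}\gamma_iu_i+\Phi D$, with $\gamma_i\in\cO_R$ not all divisible by $t$. By \eqref{eq:structure},
\[
t\Phi^{-1}v\equiv\sum_{i\le e}\sigma^{-1}(\gamma_i)\Phi^{h_i-1}f_i\pmod{tD}.
\]
This is a nonzero element of $\bar D'\cap\Phi^a\bar D$, contradicting \eqref{eq:zero}.
\end{proof}

Conversely, invertibility of these minors splits the module, over any $R$.

\begin{lemma}\label{lem:split}
Suppose that the leading principal minors of $M$ at the ends of blocks are units. Then $D(U)$ is a direct sum of modules $D(U_\beta)$, one for each block $\beta$ and formed with the weights of $\beta$. The transpose of the reduction of $U_\beta$ is the pivot of $\beta$.
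\end{lemma}

\begin{proof}
By induction, it suffices to split off the first block. Write $\bh=(\bh',\bh'')$ and $U=\left(\begin{smallmatrix}U_1&U_2\\U_3&U_4\end{smallmatrix}\right)$ accordingly, so that $U_1$ is invertible. If $G,G'\in\GL_d(\E)$ satisfy $\Phi^\bh G=G'\Phi^\bh$, then $D(U)\cong D(G'^{-1}UG)$.

First take $G=\left(\begin{smallmatrix}1&K\\0&1\end{smallmatrix}\right)$ and $G'=\left(\begin{smallmatrix}1&K'\\0&1\end{smallmatrix}\right)$ with $K'=\Phi^{\bh'}K\Phi^{-\bh''}$. The upper right block of $G'^{-1}UG$ vanishes if
\[
K=U_1^{-1}\bigl(K'(U_3K+U_4)-U_2\bigr).
\]
Every weight in $\bh'$ exceeds every weight in $\bh''$, so $K\mapsto K'$ raises the $\Phi$-adic order. The right side is thus a contraction in $K$, and a solution exists. The new diagonal blocks are congruent to $U_1$ and $U_4-U_3U_1^{-1}U_2$ modulo $\Phi$.

We may now assume $U_2=0$. Take $G=\left(\begin{smallmatrix}1&0\\K&1\end{smallmatrix}\right)$ and $G'=\left(\begin{smallmatrix}1&0\\K'&1\end{smallmatrix}\right)$ with $K=\Phi^{-\bh''}K'\Phi^{\bh'}$. This changes only the lower left block, which vanishes if $K'=(U_3+U_4K)U_1^{-1}$. The right side is a contraction in $K'$, so again a solution exists.
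\end{proof}

\subsection{The slopes of one block}\label{sec:oneblock}

\begin{proof}[Proof of Proposition~\ref{prop:newton}]
By Lemma~\ref{lem:minors}, we may assume in both parts that Lemma~\ref{lem:split} applies. By \eqref{eq:bounds}, the slopes of the summands lie in pairwise disjoint intervals, and each interval contains the slope of $\nu$ attached to the same block. It therefore suffices to treat a single block, with size $m$, largest weight $h$, and total weight $H$. Then $D$ has rank $H$, and at each geometric point $\det\Phi$ has valuation $m$.

The operator $\Psi=t^{-1}\Phi^h$ preserves $D$. Put $\Theta=t^{-m}\Phi^H$. If the block is plain, then $\Theta=\Psi^m$ preserves $D$. If the block is nilpotent, then $\Theta=\Phi^{-1}\Psi^m$. In this case $\Psi f_i=u_i$ for $i<m$ and $\Psi f_m=\Phi u_m$, so $\Psi$ acts on $D/\Phi D$ as
\[
\begin{pmatrix}M^\circ&0\\ *&0\end{pmatrix}\sigma^h .
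\]
If $M$ passes, then $\Psi^mD\subset\Phi D$, and again $\Theta$ preserves $D$.

Thus $\Theta$ preserves $D$ whenever $M$ passes. Its determinant has valuation $Hm-mH=0$ at every geometric point, so $\Theta$ is bijective on $D$, and $D$ is isoclinic of slope $m/H$. Conversely, suppose that $R$ is an algebraically closed field, the block is nilpotent, and $D$ is isoclinic. Since $m/H>1/h$, the slope of $\Psi$ is positive. Hence $\Psi$ is nilpotent on $D/\Phi D$, and $M$ passes. This proves (1).

For (2), the bijective $\sigma^H$-linear operator $\Theta$ fixes a basis of $D$. Indeed, by Lang's theorem the fixed bases modulo $t^j$ form a tower of finite \'etale covers of $\operatorname{Spec}R$, and $R$ is strictly henselian. Since $\Phi$ commutes with $\Theta$, its matrix in this basis is fixed by $\sigma^H$, and so has entries in $\cO_k$.
\end{proof}

\section{Affine Deligne--Lusztig varieties and fillings of boards}\label{sec:adlv}

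Fix a complete board and a schedule, both of size $d$, and put $b=b_\nu$. In Section~\ref{sec:element} we attach to these data a minuscule element $x$, and describe its Newton stratum by fillings. Section~\ref{sec:transfer} gives the corresponding statements for affine Deligne--Lusztig varieties.

\subsection{Construction of the minuscule element}\label{sec:element}

Let $\pi$ be the permutation for which the marked pairs are $(r_{\pi(j)},c_j)$. Put $n=\sum h_i$. We name the standard basis vectors of $L^n$ by $e_{i,l}$, where $1\le i\le d$ and $0\le l<h_i$, and call $l$ the \emph{level}. They are ordered as follows: $e_{i,l}$ comes before $e_{j,l'}$ if $l>l'$, or if $l=l'$ and $r_i\prec r_j$. Define $x\in\eW$ by
\[
xe_{j,l}=e_{j,l+1}\quad(l<h_j-1),\qquad xe_{j,h_j-1}=te_{\pi(j),0}.
\]
Since $h_j\ge2$, both $x$ and $tx^{-1}$ send each basis vector either to an earlier basis vector or to $t$ times a basis vector. Hence $x$ is minuscule, for any $\pi$.

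To compare different elements of $\eW$, we allow a small variation. A \emph{switch} is a string of four consecutive symbols $r_{i'}\,c_j\,r_i\,c_{j'}$ of the board with $h_j>h_{j'}$. Its \emph{reflection} is the simple reflection exchanging $e_{i',0}$ and $e_{i,0}$, and its \emph{entry} in a matrix $M$ is $M_{ij}$.

Let $T$ be a set of disjoint switches, and let $P$ be the parahoric subgroup generated by $I$ and their reflections. For $Y\in P$, let $Y_+$ and $Y_0$ be the diagonal blocks of $Y \bmod t$ on the vectors of positive level and of level zero. The matrices $Y_0$ form a parabolic subgroup $P_0$ of $\GL_d$. A \emph{$T$-filling} is a matrix $M$ with $M_{ij}=K_{i,\pi(j)}$ for some $K\in P_0$. For $T=\emptyset$ this is just a filling. In general, the entry of each switch is allowed to be nonzero, and the two unit conditions in the switch are replaced by invertibility of its $2\times2$ submatrix.

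\begin{prop}\label{prop:normal}
There is an isomorphism $P\cong\{T\text{-fillings}\}\times\cU$, where $\cU$ is a nonempty open subscheme of $\A^\infty$, whose first component $Y\mapsto M(Y)$ has the following properties.
\begin{enumerate}
\item For $Y\in P(R)$, the module $(\cO_R^n,Yx\sigma)$ is isomorphic to $D(U)$ for some $U$ whose reduction is the transpose of $M(Y)$.
\item For a geometric point $Y$, we have $Yx\in IwxI$, where $w$ is the product of the reflections of those switches whose entry in $M(Y)$ is nonzero.
\end{enumerate}
Neither $x$ nor this isomorphism depends on the partition into blocks.
\end{prop}

\begin{proof}
Put $D=\cO_R^n$ and $\Phi=Yx\sigma$. Modulo $t$, the operator $\Phi$ sends each basis vector to a combination of earlier ones, so $D$ is an $\E$-module. The submodule $\Phi D$ is spanned by $tD$ and the vectors of positive level.

By induction on $l<h_i$, the vector $\Phi^le_{i,0}$ is congruent modulo $t$ to a unit multiple of $e_{i,l}$ plus a combination of earlier vectors. The coefficients are regular functions of $Y_+$ alone. Inverting this triangular system gives
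\[
e_{i,h_i-1}\equiv\sum\gamma^{(i)}_{j,l}\,\Phi^le_{j,0}\pmod{tD},
\]
where the sum is over those $e_{j,l}$ which equal or come before $e_{i,h_i-1}$, and $\gamma^{(i)}_{i,h_i-1}$ is a unit. All terms have $l\ge h_i-1$, so we may define
\[
f_i=\sum\bigl[\sigma^{1-h_i}(\gamma^{(i)}_{j,l})\bigr]\,\Phi^{l-h_i+1}e_{j,0}.
\]
Then $\Phi^{h_i-1}f_i\in e_{i,h_i-1}+tD$, and hence
\[
\Phi^{h_i}f_i=tu_i\qquad\text{with}\qquad u_i\in Ye_{\pi(i),0}+\Phi D.
\]

In $D/\Phi D$ we have $f_i=Ce_{i,0}$, where $C$ is invertible, is upper triangular for our order, and depends only on $Y_+$. The $f_i$ therefore generate $D$ over $\E$. Write $u_i=\sum_j U_{ij}f_j$. The transpose of the reduction of $U$ is
\[
M(Y)_{ij}=(C^{-1}Y_0)_{i,\pi(j)}.
\]
The resulting surjection $D(U)\to D$ is an isomorphism, since both modules are free of rank $n$. This proves (1). Teichm\"uller coordinates write $P$ as the product of $P_0$ and an open subscheme $\cU\subset\A^\infty$, and $Y_+$ is a function on $\cU$. The change of coordinates $Y_0\mapsto C^{-1}Y_0$ gives the required isomorphism.

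For (2), the matrices $Y_0$ and $C^{-1}Y_0$ lie in the same Bruhat cell, so $Y\in IwI$. Thus $Y\in Iwu$, where $u$ is a product of matrices $1+aE$, with $a$ integral and $E$ the matrix unit of a switch which sends $e_{i,0}$ to $e_{i',0}$. Now $x^{-1}Ex$ is the matrix unit which sends $e_{j',h_{j'}-1}$ to $e_{j,h_j-1}$. The latter vector comes earlier, since $h_j>h_{j'}$. Hence $x^{-1}ux\in I$, and $Yx\in IwxI$.
\end{proof}

Each element $wx$ has the same form as $x$ with a different $\pi$, and so is minuscule. Let $V_T$ be the scheme of $T$-fillings which pass the schedule, and put $V=V_\emptyset$.

\begin{corollary}\label{cor:stratum}
There is an inflation $IxI\to\{\text{fillings}\}$, independent of the partition into blocks, under which $\cN_x(b)$ is the preimage of $V$.
\end{corollary}

\begin{proof}
This follows from \eqref{eq:coset}, Proposition~\ref{prop:normal} with $T=\emptyset$, and Proposition~\ref{prop:newton}(1).
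\end{proof}

\subsection{Transfer to the affine flag variety}\label{sec:transfer}

Irreducible components of Newton strata and of affine Deligne--Lusztig varieties are compared in \cite{MV}, in equal characteristic. In our situation, Proposition~\ref{prop:newton}(2) gives a direct comparison for every $F$.

\begin{prop}\label{prop:transfer}
\leavevmode
\begin{enumerate}
\item There is a bijection $J_b(F)\backslash\pi_0(X_x(b))\cong\pi_0(V)$.
\item Let $V^0$ and $V^1$ be the loci in $V_T$ where the entries of the switches are all zero and all nonzero, respectively. Suppose that both are nonempty, and let $w$ be the product of all reflections of $T$. Then $X_x(b)$ and $X_{wx}(b)$ are nonempty. If $V^0\subset\overline{V^1}$, then $X_x(b)\subset\overline{X_{wx}(b)}$. If $V^0\cap\overline{V^1}=\emptyset$, then $X_x(b)\cap\overline{X_{wx}(b)}=\emptyset$.
\end{enumerate}
\end{prop}

\begin{proof}
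Let $\cY\cong V_T\times\cU$ be the locus of $Y\in P$ for which $Yx$ has Newton polygon $\nu$. By Propositions~\ref{prop:newton} and~\ref{prop:normal}, every point $Y$ of $\cY$ with values in a strictly henselian local ring has a \emph{lift}, meaning an element $g$ satisfying \eqref{eq:rep}. Over an algebraically closed field, the lift is unique up to $J_b(F)$.

For (1), take $T=\emptyset$. For $Y\in\cY(k)$ with lift $g$, let $\varphi(Y)$ be the $J_b(F)$-orbit of the connected component of $gI$. By \eqref{eq:rep}, the map $\varphi$ is surjective.

Suppose that $Y,Y'\in\cY(k)$ lie on one irreducible component $V'\times\cU$. Both are then in the image of a morphism $C\to\cY$, where $C$ is the perfection of an irreducible normal variety. Indeed, take the product of the normalization of $V'$ with an open subset of a line through the two points of $\cU$. Let $\Omega$ be an algebraic closure of the function field of $C$. The strict henselization of $C$ at any closed point embeds in $\Omega$. Lifting over these rings shows that lifts of $Y$ and of $Y'$ are specializations of two lifts of the same point of $\cY(\Omega)$. The latter two lifts differ by an element of $J_b(F)$, so $\varphi(Y)=\varphi(Y')$. Hence $\varphi$ factors through $\pi_0(\cY)=\pi_0(V)$.

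To construct the inverse, send $gI\in X_x(b)(k)$ to the connected component of the point $Y$ in \eqref{eq:rep}. Any other choice of representative replaces $Y$ by $i^{-1}Yx\sigma(i)x^{-1}$ with $i\in I\cap x^{-1}Ix$. This group is connected, being an open subscheme of $\A^\infty$, so the component is well defined. The resulting map is $J_b(F)$-invariant. It is locally constant because \eqref{eq:rep} can be arranged \'etale locally. This proves (1).

For (2), Proposition~\ref{prop:normal}(2) shows that a lift of $Y$ lies in $X_x(b)$ or $X_{wx}(b)$ exactly when $M(Y)$ lies in $V^0$ or $V^1$, respectively. In particular both varieties are nonempty. Let $gI\in X_x(b)(k)$, with $g$ a lift of $(M,u)\in V^0\times\cU$.

Suppose that $M\in\overline{V^1}$. Lift the family with constant second coordinate $u$ over the strict henselization of $V_T$ at $M$. After translation by an element of $J_b(F)$, the closed point of this lift is $gI$, and one of its generizations lies in $X_{wx}(b)$. Thus $gI\in\overline{X_{wx}(b)}$.

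Conversely, suppose that $gI\in\overline{X_{wx}(b)}$. By \eqref{eq:rep}, an \'etale neighborhood of $gI$ in $\{gI\mid g^{-1}b\sigma(g)\in PxI\}$ maps to $V_T$. \'Etale maps are open, so a point above $gI$ lies in the closure of the preimage of $X_{wx}(b)$. Its image lies in $V^0\cap\overline{V^1}$.
\end{proof}

\section{Construction of the boards}\label{sec:boards}

This section concerns only matrices over $k$-algebras. For any board and schedule of the same size, we continue to write $V$ for the scheme of fillings which pass. We introduce registers in Section~\ref{sec:registers}, define two operations on them in Section~\ref{sec:operations}, and combine these operations in Section~\ref{sec:assembly} to prove the following.

\begin{thm}\label{thm:board}
For every binomial system $\Sigma$ in $N$ variables, there exist a complete board and a schedule, both independent of $q$, such that the following hold for every $q$.
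\begin{enumerate}
\item There is an inflation $V\to Z_\Sigma(q)$.
\item The first $N$ blocks are plain of size two, and $\xi_i$ pulls back to the upper left entry of the $i$th pivot.
\end{enumerate}
There are also a complete board, a schedule, and a set $T$ of $N$ disjoint switches, all independent of $q$, with an inflation $V_T\to Z_\Sigma(q)$ under which the $\xi_i$ pull back to the entries of the switches.
\end{thm}

\subsection{Registers}\label{sec:registers}

\begin{definition}
A \emph{register} $\rho$ is an interval of a board which consists of a \emph{first row}, then one or more \emph{inner pairs}, and then a \emph{last column}. Each inner pair is a row followed by a column. The \emph{content} $\kappa(\rho)$ of $\rho$ in a filling is the product of the entries at its unmarked inner pairs.
\end{definition}

Until the last step of the construction, every board will be a concatenation of registers. When the rows and columns are listed in the order $\prec$, a filling $M$ is then block upper triangular, with one Hessenberg block $M_\rho$ for each register. Let $r$ and $c$ be the first row and last column of $\rho$. Deleting them from $M_\rho$ leaves a triangular matrix, with the entries of the inner pairs on its diagonal. If $M$ is invertible, Cramer's rule therefore gives
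\begin{equation}\label{eq:cramer}
(M^{-1})_{c,r}=(\text{unit})\cdot\kappa(\rho).
\end{equation}

The \emph{initial board} on $N_0$ variables is the concatenation of the registers
\[
r_{2i}\ \ r_{2i-1}\,c_{2i-1}\ \ c_{2i}\qquad(i=1,\dots,N_0),
\]
with no marked pairs. We give it the plain blocks $\{2i-1,2i\}$. The pivots are the $2\times2$ diagonal blocks of $M$, and the contents are their upper left entries $M_{2i-1,2i-1}$. The contents define an inflation $V\to\A^{N_0}$.

\subsection{Merging and comparing registers}\label{sec:operations}

Each operation inserts new rows and columns into the board, without separating any inner pair. The new symbols receive the next available indices and form new blocks at the end of the schedule. The old entries are subject to the same conditions as before, so deleting the new rows and columns defines a morphism $V_{\mathrm{new}}\to V_{\mathrm{old}}$. We postpone the requirement that the weights decrease until Section~\ref{sec:assembly}.

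To \emph{merge} two consecutive registers $\rho\prec\rho'$, insert a row just before the last column of $\rho$ and a column just after the first row of $\rho'$. Mark the two pairs so formed, and add a plain block of size one.

\begin{lemma}\label{lem:merge}
Merging replaces $\rho$ and $\rho'$ by one register with content $\kappa(\rho)\kappa(\rho')$. The morphism $V_{\mathrm{new}}\to V_{\mathrm{old}}$ is an inflation.
\end{lemma}

\begin{proof}
The first statement is clear. The new entries which are not forced to vanish are independent coordinates in $\A^1$ or $\Gm$. The entry in the new row and new column is unconstrained, and the new pivot is this entry minus a function of the other entries. Its nonvanishing is an open condition which can be met over every point of $V_{\mathrm{old}}$.
\end{proof}

To \emph{border} a register $r\cdots c$, replace it by $r'\,r\,c'\cdots r''\,c\,c''$, where the primed symbols are new, and mark the pairs $(r,c')$ and $(r'',c)$. The result is a register with the same content.

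To \emph{compare} two registers $\rho\prec\rho'$ \emph{with weight $h$}, border both of them. They need not be consecutive. Name the new symbols in the order in which they appear:
\[
r'_1\prec c'_1\prec r'_2\prec c'_2\prec r'_3\prec c'_3\prec r'_4\prec c'_4 .
\]
Assign indices to the rows in the order $r'_2,r'_3,r'_4,r'_1$, and to the columns in the order $c'_3,c'_1,c'_2,c'_4$. Add a plain block of size one, followed by a nilpotent block of size three and weight $h$.

\begin{example}
Comparing the two registers of the initial board on two variables gives
\[
r_8\,[r_2c_6]\,(r_1c_1)\,[r_5c_2]\,c_7\qquad r_6\,[r_4c_5]\,(r_3c_3)\,[r_7c_4]\,c_8,
\]
where square brackets indicate marked pairs. The blocks are $\{1,2\}$, $\{3,4\}$, $\{5\}$, and $\{6,7,8\}$. The next lemma shows that $V$ is an inflation of the hypersurface $M_{11}=\lambda M_{33}^{q^h}$.
\end{example}

\begin{lemma}\label{lem:compare}
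After comparing $\rho\prec\rho'$ with weight $h$, the morphism $V_{\mathrm{new}}\to V_{\mathrm{old}}$ factors through an inflation
\[
V_{\mathrm{new}}\longrightarrow\bigl\{(M,\lambda)\in V_{\mathrm{old}}\times\Gm\ \big|\ \kappa(\rho)=\lambda\,\kappa(\rho')^{q^h}\bigr\}.
\]
\end{lemma}

\begin{proof}
Put $\kappa=\kappa(\rho)$, $\kappa'=\kappa(\rho')$, and $Q=q^h$. Let $M$ be the old filling, and call an entry a \emph{border entry} if exactly one of its row and column is new. Let $S$ be the Schur complement of $M$ in the new filling, with $S_{ij}$ in row $r'_i$ and column $c'_j$. For $i\le j$, the entry of the filling at $(r'_i,c'_j)$ is unconstrained, so we may use $S_{ij}$ as a coordinate in its place. For $i>j$, this entry of the filling is zero.

The entry $(M^{-1})_{c,r}$ vanishes if the register of $c$ comes after the register of $r$. Among the old columns, the rows $r'_3,r'_4$ are supported on $\rho'$ and later registers. Among the old rows, the columns $c'_1,c'_2$ are supported on $\rho$ and earlier registers. Hence $S_{ij}=0$ for $i\ge3$ and $j\le2$.

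Similarly, $r'_2$ is supported on the last column of $\rho$ and on later registers, and $c'_1$ is supported on the first row of $\rho$ and on earlier registers. So $-S_{21}$ is the product of two marked entries and the entry \eqref{eq:cramer}. The same argument applies to $S_{43}$. Thus
\[
S=\begin{pmatrix}
S_{11}&S_{12}&S_{13}&S_{14}\\
\alpha\kappa&S_{22}&S_{23}&S_{24}\\
0&0&S_{33}&S_{34}\\
0&0&\alpha'\kappa'&S_{44}
\end{pmatrix},
\]
where $\alpha$ and $\alpha'$ are invertible functions of $M$ and the border entries.

The new minors are units exactly when $S_{23}$ is a unit and both diagonal $2\times2$ blocks of $S$ are invertible. Assume this. The column $y=(S_{33},\alpha'\kappa')^{\mathsf T}$ and the row $z=(\alpha\kappa,S_{22})$ are then unimodular. After eliminating $S_{23}$, the upper left $2\times2$ corner of the last pivot is $-yz/S_{23}$. The nilpotency condition is $yz\,\sigma^h(yz)=0$, and by unimodularity this is equivalent to $z\,\sigma^h(y)=0$. Since $\sigma^h(y)$ is unimodular, this holds if and only if
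\[
(\alpha\kappa,\ S_{22})=\lambda_0\bigl((\alpha'\kappa')^Q,\ -S_{33}^Q\bigr)
\]
for some $\lambda_0$. The element $\lambda_0$ is unique, and it is a unit because $z$ is unimodular.

Put $\lambda=\lambda_0\alpha'^Q/\alpha$. The first coordinate of the last equation becomes $\kappa=\lambda\kappa'^Q$, and the second coordinate determines $S_{22}$. The border entries which are not forced to vanish and the other $S_{ij}$ with $i\le j$ are subject only to open conditions. For every $(M,\lambda)$, these conditions are met by taking all marked border entries and $S_{11},S_{23},S_{33},S_{44}$ equal to $1$, and $S_{12}=S_{34}=0$.
\end{proof}

\subsection{Reaching an arbitrary system}\label{sec:assembly}

The weights of a schedule must decrease, so we cannot choose the exponent of each comparison freely. We get around this by comparing in groups of three.

Let $\kappa$ and $\kappa'$ be the contents of two registers, in either order, and let $e\ge0$. Take two unused initial registers which come after both, with contents $v$ and $v'$ in this order. Three comparisons, of weights $h,h',h''$ with $h=h'+h''+e$, impose
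\[
\kappa=\lambda_1v'^{\,q^h},\qquad\kappa'=\lambda_2v^{q^{h'}},\qquad v=\lambda_3v'^{\,q^{h''}}.
\]
Our rings are perfect, so the last two equations determine $v$ and $v'$. The first equation then becomes
\begin{equation}\label{eq:triple}
\kappa=\lambda\,\kappa'^{\,q^e},\qquad\text{where }\lambda=\lambda_1\bigl(\lambda_2\lambda_3^{q^{h'}}\bigr)^{-q^e}.
\end{equation}
The net effect is to impose \eqref{eq:triple}, and to replace $v,v'$ by free coordinates $\lambda_2,\lambda_3\in\Gm$.

\begin{proof}[Proof of Theorem~\ref{thm:board}]
Write each side of each equation \eqref{eq:system}, omitting $\lambda_l$, as a nonempty product of factors $\xi_i^{q^e}$, with repetitions allowed. Begin with the initial board on the following variables, in this order:
\begin{enumerate}
\item[(a)] $\xi_1,\dots,\xi_N$;
\item[(b)] one variable $\eta$ for each factor, with the factors of any one side consecutive;
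\item[(c)] two auxiliary variables for each factor, and two for each equation.
\end{enumerate}
For each factor $\xi_i^{q^e}$, use \eqref{eq:triple} to impose $\eta=\lambda_\eta\xi_i^{q^e}$. Next, merge the registers of each side into a single register. Finally, for each equation, use \eqref{eq:triple} with $e=0$ to relate the registers of its two sides.

Inflations are stable under composition and base change. By Lemmas~\ref{lem:merge} and~\ref{lem:compare}, the resulting scheme $V$ is therefore an inflation of the scheme defined by all the equations imposed. We eliminate the auxiliary variables and the variables $\eta$, and absorb the $\lambda_\eta$ into the units of the final equations. This identifies the latter scheme with the product of $Z_\Sigma(q)$ and a torus. Hence $V\to Z_\Sigma(q)$ is an inflation.

We choose the weights from the last block to the first, all at least $3$. A comparison of weight $h$ receives the weights $(h+1)$ and $(h,h,h-1)$. For each group of three comparisons, take $h''\ge4$ such that $h''-1$ exceeds all later weights, and put $h'=h''+3$ and $h=h'+h''+e$. Every other block is plain, and receives any weight exceeding all later ones. This gives a schedule which does not depend on $q$.

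It remains to complete the board. Insert a new column just after each row which is in no marked pair, and a new row just before each column which is in no marked pair. Mark the pairs so formed. There are equally many new rows and columns, and we put them in a last plain block of weight $2$. Every filling of a complete board is invertible, so this step multiplies $V$ by a product of copies of $\A^1$ and $\Gm$. This proves (1), and (2) holds by the choice of initial board.

For the last assertion, complete the board in the same way, except at the inner pairs $r\,c$ which carry $\xi_1,\dots,\xi_N$. Replace each of these by $r^*\,c\,r\,c^*$, where $r^*,c^*$ are new and $(r^*,c)$, $(r,c^*)$ are marked. This string is a switch, since $c^*$ has weight $2$. The restriction of a $T$-filling to the old rows and columns is a filling of the old board, and the entry of the switch is $\xi_i$. The new entries which are not forced to vanish are subject only to open conditions, which can be met for any values of the old entries. So $V_T\to Z_\Sigma(q)$ is an inflation.
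\end{proof}

\section{Prescribing the dependence on the residue field}\label{sec:proofs}

We now prove the results of the introduction. Section~\ref{sec:proofuniv} treats universality and its two direct consequences. Sections~\ref{sec:proofclosure} and~\ref{sec:proofcomp} choose the binomial systems which control closure relations and connected components.

\subsection{Universality}\label{sec:proofuniv}

\begin{proof}[Proof of Theorem~\ref{thm:universality}]
Corollary~\ref{cor:stratum} and Theorem~\ref{thm:board}(1) give inflations $\cN_x(b_\nu)\to V\to Z_\Sigma(q)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:more}]
For (1), write $Z$ as the perfection of $\operatorname{Spec}k[\Gamma]$, where $\Gamma$ is the image of $\Z_{\ge0}^N$ under a surjection $\Z^N\to\Z^e$ with kernel $\Lambda$. Choose a basis of $\Lambda$, and write its elements as differences $A_l-B_l$ of nonzero vectors in $\Z_{\ge0}^N$. These vectors define a system $\Sigma$ with constant exponents. The open subset of $Z_\Sigma(q)$ where all $\xi_i\neq0$ is the torus $\Gm^N$. Its closure is an irreducible component, and is the toric variety of the monoid $\Z_{\ge0}^N+\Lambda\cong\Gamma\times\Lambda$. This is the product of $Z$ and a torus. Now apply Theorem~\ref{thm:universality} and Lemma~\ref{lem:inflation}.

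For (2), by the same two results it suffices to find a suitable $Z_\Sigma(q)$. Put $a=q+1$, and take the system
\[
\xi^{am}=\lambda_0\eta^{am},\qquad\theta_1\xi^a=\lambda_1\theta_1\eta^a,\qquad\theta_2\xi^m=\lambda_2\theta_2\eta^m.
\]
The locus $\xi=\eta=0$ is closed and irreducible of dimension five. On its complement $\xi\eta\ne0$, and the vanishing pattern of $(\theta_1,\theta_2)$ divides this complement into four tori of dimension four. So there are five irreducible components.

Each component is stable under simultaneous scaling of $\xi,\eta,\theta_1,\theta_2$, which contracts it onto its image in $\Gm^3$. The connected components of an intersection of two components therefore correspond to those of the intersection of their images. The five images are $\Gm^3$ twice, the subtori $\{\lambda_0=\lambda_1^m\}$ and $\{\lambda_0=\lambda_2^a\}$, and the subtorus $\{(s^{am},s^a,s^m)\}$, which lies in all the others. The third and fourth meet in the group $\{\lambda_1^m=\lambda_2^a\}$. This group has $\gcd(a,m)$ components, because $a$ is prime to the characteristic. Every other pair of images is nested.
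\end{proof}

\subsection{Closure relations}\label{sec:proofclosure}

Let $\cS$ be a finite or cofinite set of prime powers. For a finite set $\cS_0\subset\Z$, the polynomial $\prod_{a\in\cS_0}\bigl(2(q-a)^2-1\bigr)$ in $q$ is negative on $\cS_0$ and positive at all other integers. Hence there are nonzero polynomials $A_\cS,B_\cS$ with nonnegative integer coefficients such that $A_\cS(q)>B_\cS(q)$ for $q\in\cS$, and $A_\cS(q)<B_\cS(q)$ for all other prime powers. Consider the equation
\begin{equation}\label{eq:basic}
\xi^{A_\cS(q)}=\lambda\,\xi^{B_\cS(q)}\zeta.
\end{equation}

\begin{lemma}\label{lem:basic}
In the scheme defined by \eqref{eq:basic}, put $Z^0=\{\xi=\zeta=0\}$ and $Z^1=\{\xi\ne0\}=\{\xi\zeta\ne0\}$. Both are nonempty. If $q\in\cS$, then $Z^0\subset\overline{Z^1}$. If $q\notin\cS$, then $Z^1$ is open and closed.
\end{lemma}

\begin{proof}
Put $e=A_\cS(q)-B_\cS(q)$. On $Z^1$, the coordinates $\xi$ and $\lambda$ are arbitrary units, and $\zeta=\xi^e/\lambda$. If $e>0$, we reach every point of $Z^0$ by letting $\xi$ tend to $0$ with $\lambda$ fixed. If $e<0$, then $Z^1$ is the closed subset $\{\lambda\xi^{-e}\zeta=1\}$.
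\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closure}]
Apply Theorem~\ref{thm:board} to the single equation \eqref{eq:basic}, with $(\xi_1,\xi_2)=(\xi,\zeta)$.

For (1), replace the first four weights by $h+3,h+2,h+1,h$, where $h$ exceeds all later weights. We form two schedules with these weights, keeping all later blocks. In the first, each of the indices $1,2,3,4$ is a plain block. In the second, $\{1,2\}$ and $\{3,4\}$ are nilpotent blocks. Let $\nu$ and $\nu'$ be their polygons.

By Theorem~\ref{thm:board}(2), a filling passes the first schedule if and only if it lies in $V$ and $\xi\zeta\ne0$. It passes the second if and only if it lies in $V$ and $\xi=\zeta=0$. The two schedules give the same element $x$ and the same morphism in Corollary~\ref{cor:stratum}. So the preimage of $V$ in $IxI$ is an inflation of the scheme defined by \eqref{eq:basic}, in which $\cN_x(b_\nu)$ and $\cN_x(b_{\nu'})$ are the preimages of $Z^1$ and $Z^0$. Lemmas~\ref{lem:inflation} and~\ref{lem:basic} now give (1).

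For (2), use the last assertion of Theorem~\ref{thm:board}. The loci $V^0$ and $V^1$ of Proposition~\ref{prop:transfer}(2) are the preimages of $Z^0$ and $Z^1$. That proposition, together with Lemmas~\ref{lem:inflation} and~\ref{lem:basic}, proves (2) with $x'=wx$.
\end{proof}

\subsection{Connected components}\label{sec:proofcomp}

Finally, we link several copies of \eqref{eq:basic} into a chain, in which the value of $q$ determines which links are broken.

\begin{proof}[Proof of Theorem~\ref{thm:components}]
Let $m$ be the maximum of $f$. For $1\le j\le m$, the set $\cS_j=\{q\mid f(q)\le j\}$ is finite or cofinite. Let $\Sigma$ be the system
\[
\xi_j^{A_{\cS_j}(q)}=\lambda_j\,\xi_j^{B_{\cS_j}(q)}\zeta_j\quad(1\le j\le m),\qquad
\xi_{j+1}=\lambda'_j\,\xi_j\theta_j\quad(1\le j<m).
\]
By Theorem~\ref{thm:board}(1), Lemma~\ref{lem:inflation}, and Proposition~\ref{prop:transfer}(1), it suffices to show that $Z_\Sigma(q)$ has $f(q)$ connected components.

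If $\xi_j=0$, then $\xi_{j+1}=0$. Hence $Z_\Sigma(q)$ is the disjoint union of loci $Z_0,\dots,Z_m$, where on $Z_j$ the nonzero $\xi_i$ are exactly $\xi_1,\dots,\xi_j$. On $Z_j$, these coordinates and all $\lambda_i,\lambda_i'$ are arbitrary units, while $\zeta_i$ and $\theta_i$ are determined for $i\le j$ and arbitrary for $i>j$. So each $Z_j$ is irreducible.

If $q\notin\cS_j$, then $\{\xi_j\ne0\}=Z_j\cup\dots\cup Z_m$ is open and closed, by Lemma~\ref{lem:basic}. If $q\in\cS_j$, consider the curve in $Z_j$ on which $\xi_j=s$, all the other arbitrary units equal $1$, and $\zeta_i=\theta_i=0$ for $i>j$. Every coordinate on this curve is a polynomial in $s$, and setting $s=0$ gives a point of $Z_{j-1}$. Thus $Z_{j-1}\cup Z_j$ is connected.

The number of connected components of $Z_\Sigma(q)$ is therefore
\[
1+\#\{1\le j\le m\mid q\notin\cS_j\}=1+\#\{1\le j\le m\mid j<f(q)\}=f(q).\qedhere
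\]
\end{proof}

\end{document}
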